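\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:Main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\gab}{g_{\mathrm{ab}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Almost totally degenerate \'etale covers]
{Almost totally degenerate \'etale covers\\ of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
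Let $X$ be a smooth proper curve of genus at least two over $\C_p$, or over any complete algebraically closed field of mixed characteristic. In this paper we prove that for every $\varepsilon>0$ there is a finite \'etale cover $Y\to X$ whose toric rank is at least $(1-\varepsilon)g(Y)$. The corresponding loops in the Berkovich skeleton of $Y$ can moreover be made arbitrarily long. We first convert a fixed proportion of the genus into long annuli by modifying a cyclic $p$-power cover near the zeros of a differential form. This construction is uniform in the curve, which allows us to iterate it. As an application, we show that every number in $[0,1]$ is the limit of the ratio of toric rank to genus along a cofinal tower of covers of $X$. Finally, we show that for $p=2,3$ the ratio already approaches $1$ on Galois covers.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a complete algebraically closed non-archimedean field of characteristic $0$ and residue characteristic $p>0$, and let $X/K$ be a smooth proper connected curve of genus $g(X)\geq 2$. The dual graph $\Sigma(X)$ of its stable reduction is a metric graph, and its first Betti number $t(X)$ is the toric rank of the Jacobian of $X$. We have $t(X)\leq g(X)$, with equality exactly for Mumford curves. In residue characteristic zero, all \'etale covers of a curve with good reduction again have good reduction. In mixed characteristic, wild ramification along the special fiber creates new components and new loops. This phenomenon is the subject of Tamagawa's \emph{resolution of nonsingularities} \cite{Tam04}, and it is a basic tool in $p$-adic anabelian geometry. It raises the question of how degenerate the \'etale covers of a given curve can be: what is the supremum of $t(Y)/g(Y)$ over all connected finite \'etale covers $Y\to X$? In this paper we show that it is $1$, for every curve and every prime.

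\begin{mainthm}
Let $\varepsilon>0$ and let $L\geq 1$ be an integer. Every curve $X/K$ of genus at least two has a connected finite \'etale cover $Y$ such that $\Sigma(Y)$ contains at least $(1-\varepsilon)g(Y)$ edges of length at least $L$ whose removal leaves it connected. In particular,
\[
t(Y)\geq (1-\varepsilon)\,g(Y).
\]
\end{mainthm}

A component of positive genus is dominated by a component of positive genus in every cover. We thus cannot take $\varepsilon=0$ unless $X$ is already a Mumford curve.

We explain the method for odd $p$. A class $c\in H^1(X,\Z_p(1))$ gives a tower of $\mu_{p^n}$-covers $X_n(c)\to X$ and a differential form $\omega_c$. Over a very small disc around a simple zero of $\omega_c$, the cover $X_n(c)$ consists of $p^{n-1}$ copies of a piece with reduction $z^p-z=\xi^2$. We remove these pieces and insert annuli in their place, mapping to the disc by
\[
\xi=w^p-\tfrac12 w^{2-p}.
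\]
The outer end of this annulus fits onto $X_n(c)$. The inner end is tame of degree $p-2$, and we attach it to an auxiliary tame cover of $X$. The result is an \'etale cover of $X$ in which the removed components have given way to long edges. We call this operation \emph{surgery}.

One surgery accounts for only a small proportion of the genus, and a second wild cover will in general destroy the loops made by the first. We deal with this using the \emph{depth} of a cover, which measures how far a disc has to be shrunk before the cover splits over it. If we cut a curve along annuli and cap off the ends, then a cover of the new curve can be pasted back to a cover of the old one, provided that the annuli are long compared to the depth. The loops through these annuli then survive. Since the new curve depends on the length of the annuli, this is only useful if the depth is bounded independently of the curve. The main technical point is thus to carry out the surgery \emph{uniformly}: we obtain a proportion of at least $1/(15p)$, at a depth that depends only on $p$ and the desired length, see Proposition \ref{pro:Surgery}. Theorem \ref{thm:Main} then follows by induction.

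We use the theorem to produce covers with very large component groups, and to show that $t/g$ can be made to converge to any number in $[0,1]$ along a cofinal tower, see Corollaries \ref{cor:Component} and \ref{cor:Limits}. The covers obtained by surgery are in general not Galois. For Galois covers we obtain the proportion $\min\{1,2/(p-1)\}$ in Theorem \ref{thm:Galois}, which is optimal for $p=2,3$.

\subsection{Relation to earlier work}

Suppose that $X$ has good reduction. Galois covers of degree prime to $p$ then have good reduction, and Galois covers of $p$-power degree have toric rank zero by a theorem of Raynaud \cite{Ray90}. Tamagawa \cite{Tam04} showed for curves over $\overline{\Q}_p$ that every closed point of the stable reduction lies below a new component in some \'etale cover. This was extended to all semistable models by Lepage \cite{Lep13} for Mumford curves, and by Mochizuki and Tsujimura \cite{MT24} for all hyperbolic curves over $\overline{\Q}_p$. The recent preprint \cite{OAI26} constructs covers with one prescribed sheet. These results control a cover at prescribed places. To our knowledge they give no lower bound for the proportion of the genus that degenerates, and we do not know of an earlier statement of the question in this quantitative form. Large ratios do occur for special curves. For a Shimura curve with good reduction at a prime of norm $q$, the cover of Iwahori level has $t/g$ close to $(q-1)/(q+1)$, see \cite{Car86}.

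Several of our ingredients are known. The passage from a zero of $\omega_c$ to an Artin--Schreier component of $X_n(c)$ is due to Lepage \cite[Section 2.2]{Lep13}. For $p=2$ the relevant disc is off-center, as it is for the cyclic three-point covers in \cite{Obu12}. The idea of changing a cover over the tails of its stable reduction goes back to Raynaud's auxiliary covers \cite{Ray99}, see also \cite{Wew03}. The map that we insert for odd $p$ lifts one of Abhyankar's trinomial covers of the affine line \cite{Abh57}. We obtain components of large $p$-rank from Raynaud's theta divisor \cite{Ray82}, as in Tamagawa's work on $p$-averages \cite{Tam03}. What we add is the use of these replacements to create long edges, the uniform estimate in Proposition \ref{pro:Zeros}, and the induction on the depth.

\subsection{Outline of the paper}

In Section \ref{sec:Prelim} we define cut systems and the depth of a cover, and we prove the pasting lemma. Section \ref{sec:Main} contains the proof of Theorem \ref{thm:Main}. We find the required zeros in Sections \ref{sec:LogForms} and \ref{sec:Zeros}, we perform the surgery in Sections \ref{sec:Local} and \ref{sec:Surgery}, and we iterate it in Section \ref{sec:Induction}. In Section \ref{sec:Applications} we give the applications, followed by some open questions.

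\subsection{Notation}

\begin{itemize}
\item $K$ has valuation $v$ with $v(p)=1$, valuation ring $\OO$, maximal ideal $\mathfrak{m}$ and residue field $k$.
\item Curves are smooth, proper and connected. Curves over $K$ have genus at least two, and we identify them with their Berkovich analytifications.
\item A \emph{cover} is a finite \'etale morphism, unless it is called branched. Analytic covers of curves are algebraic by GAGA. A cover is \emph{split} if it is a disjoint union of copies of the base.
\item We write $\kappa(X)=g(X)-1$. A connected cover $Y\to X$ of degree $d$ has $\kappa(Y)=d\kappa(X)$.
\item An \emph{open disc} in $X$ is an open subspace isomorphic to $\{v(x)>0\}$. An \emph{annulus of length $L$} is an open subspace isomorphic to $\{0<v(w)<L\}$.
\end{itemize}

\section{Preliminaries}\label{sec:Prelim}

This section sets up the induction. We introduce cut systems in Section \ref{sec:Cut} and the depth in Section \ref{sec:Depth}, and we combine the two in Section \ref{sec:Paste}. In Section \ref{sec:Tame} we use covers of degree prime to $p$ to bring a curve into a convenient shape.

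\subsection{Skeleta and cut systems}\label{sec:Cut}

We refer to \cite{BPR13} for the structure of analytic curves. The graph $\Sigma(X)$ is a deformation retract of $X$, and the inverse image of an open segment in an edge is an annulus of the same length. Every open disc in $X$ is disjoint from $\Sigma(X)$ and retracts to a single point. We have
\[
g(X)=t(X)+\gab(X),
\]
where $\gab(X)$ is the sum of the genera of the residue curves of the points of type $2$.

\begin{definition}
A \emph{cut system} of length $L$ and size $m$ on $X$ is a set of $m$ pairwise disjoint annuli of length $L$ whose union has connected complement. We write $t_L(X)$ for the maximal size of a cut system of length $L$.
\end{definition}

\begin{remark}\label{rem:Edges}
Since the complement is connected, the central segment of each annulus in a cut system lies on an embedded circle, and thus inside an edge of $\Sigma(X)$. These edges are distinct. It follows that $t_L(X)$ is the maximal number of edges of length at least $L$ whose removal leaves $\Sigma(X)$ connected. In particular $t_L(X)\leq t(X)$. The complement stays connected if we replace each annulus by a concentric subannulus.
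\end{remark}

\subsection{The depth of a cover}\label{sec:Depth}

\begin{definition}
Let $N\geq 0$ be an integer. A cover $Y\to X$ has \emph{depth at most $N$} if for every open disc $D\subset X$ and every isomorphism $D\simeq\{v(x)>0\}$, it is split over $\{v(x)>N\}$.
\end{definition}

A composition of covers of depths at most $N$ and $N'$ has depth at most $N+N'$. A Galois cover of degree prime to $p$ is split over open discs, and over annuli it is a disjoint union of Kummer covers \cite[Section 6.3]{Ber93}. It thus has depth $0$. For cyclic $p$-power covers we use the following lemma.

\begin{lemma}\label{lem:Kummer}
Let $D$ be an open polydisc and let $(c_n)\in\varprojlim H^1(D,\mu_{p^n})$. There is a unique unit $f$ on $D$ with $f(0)=1$ such that $c_n$ is the class of $y^{p^n}=f$ for all $n$.
\end{lemma}

\begin{proof}
Write $D_r$ for the closed polydisc of radius $r<1$ in $D$, and normalize all units to have the value $1$ at the origin. A unit $u$ on $D_r$ satisfies $|u-1|\leq s/r$ on $D_s$ for $s<r$. The powers $u^{p^j}$ thus tend to $1$ on $D_s$, uniformly in $u$. This gives uniqueness.

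Since $\Pic(D_r)=0$, the class $c_n$ is given on $D_r$ by a unit $f_n$, and $f_{n+1}=f_nu_n^{p^n}$ for a unit $u_n$. On $D_s$ the $f_n$ converge to a unit $f$, and
\[
f=f_n\cdot\Big(\prod_{j\geq n}u_j^{p^{j-n}}\Big)^{p^n}.
\]
By uniqueness these limits glue as $s\to 1$. The isomorphisms of torsors also glue, once they are normalized over the origin.
\end{proof}

We write $T(X)=H^1(X,\Z_p(1))$. This is the Tate module of the Jacobian, so it surjects onto every $H^1(X,\mu_{p^n})$. For $c\in T(X)$, we denote the associated $\mu_{p^n}$-torsor by $X_n(c)\to X$. It is connected if $c\notin pT(X)$.

\begin{definition}
Let $D\subset X$ be an open disc with coordinate $x$. We write $f_c\in 1+x\OO[[x]]$ for the unit attached to $c$ by Lemma \ref{lem:Kummer}, and we set $\omega_c=df_c/f_c\in\OO[[x]]dx$.
\end{definition}

The map $c\mapsto\omega_c$ is additive. It sends $p^jT(X)$ into $p^j\OO[[x]]dx$, so it is $\Z_p$-linear. For $v(x)>n+1$ we have $v(f_c-1)>n+1/(p-1)$, so that $f_c$ has a $p^n$-th root there. We conclude that $X_n(c)\to X$ has depth at most $n+1$.

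\subsection{Cutting and pasting}\label{sec:Paste}

Let $Y$ be a curve with a cut system of length $L+2N$ and size $m<\kappa(Y)$. We write each of its annuli as
\[
\{-N-L/2<v(w)<N+L/2\}.
\]
We call $\{v(w)=0\}$ its \emph{core} and $\{-L/2<v(w)<L/2\}$ its \emph{middle part}.

\begin{definition}\label{def:Cut}
Remove the cores from $Y$. For each annulus, glue the disc $\{v(w)>-N-L/2\}\subset\mathbb{P}^1$ onto the half where $v(w)<0$, and the disc $\{v(w)<N+L/2\}\subset\mathbb{P}^1$ onto the half where $v(w)>0$. The resulting proper curve $Y^\dagger$ is the \emph{cut curve}. The $2m$ subdiscs $\{v(w)>-L/2\}$ and $\{v(w)<L/2\}$ of the attached discs are its \emph{caps}.
\end{definition}

The cut curve is connected, with $t(Y^\dagger)=t(Y)-m$ and $\gab(Y^\dagger)=\gab(Y)$. We thus have $\kappa(Y^\dagger)=\kappa(Y)-m\geq 1$. The complement of the caps in $Y^\dagger$ is the complement of the middle parts in $Y$.

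Let $Z\to Y^\dagger$ be a cover of degree $d$ and depth at most $N$. It is split over the caps. For each annulus, choose a bijection between the sheets over its two caps. We can then glue the restriction of $Z$ to the complement of the cores to $d$ copies of each middle part. This gives a cover $Y'\to Y$ of degree $d$, which we call a \emph{pasting} of $Z$.

\begin{lemma}\label{lem:Paste}
Suppose that $Z$ is connected. Then $Y'$ is connected, the cover $Y'\to Y$ has depth at most $N$, and for every integer $r\geq 1$ we have
\[
t_L(Y')\geq t_{rL}(Z)+(1-2/r)\,dm.
\]
\end{lemma}

\begin{proof}
An open disc in $Y$ retracts to a single point of $\Sigma(Y)$, so it is either contained in a core or disjoint from all cores. In the first case $Y'$ is split over it. In the second case it is an open disc in $Y^\dagger$ over which $Y'$ and $Z$ agree. This gives the bound on the depth.

Take a cut system of length $rL$ and maximal size on $Z$, and divide each of its annuli into $r$ concentric annuli of length $L$. Each of the $2dm$ open discs above the caps meets at most one of these smaller annuli. In all but at most $2dm/r$ of the original annuli, we can thus select a smaller annulus that avoids these discs. The selected annuli lie in $Y'$, and we add the $dm$ copies of the middle parts to them.

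The complement of this collection in $Y'$ is obtained from $Z$ by removing the selected annuli and then the $2dm$ discs. The first step leaves a connected space. So does the second, since an open disc has a single boundary point. It follows that $Y'$ is connected and that the collection is a cut system.
\end{proof}

\subsection{Covers of degree prime to $p$}\label{sec:Tame}

By the \emph{components} and \emph{nodes} of $X$ we mean the normalized irreducible components and the nodes of its stable reduction. There are at most $3\kappa(X)$ nodes. For a prime $\ell\neq p$, we write $X[\ell]\to X$ for the maximal abelian cover of exponent $\ell$ that extends to an \'etale cover of the stable model. Over each component $C$, it induces copies of the maximal abelian \'etale cover $C[\ell]\to C$ of exponent $\ell$.

We use Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Ray82} in the following form. If $C/k$ has genus at least two, then there is a divisor $\Theta$ on its Jacobian such that the Frobenius map $H^1(C,\mathcal{L})\to H^1(C,\mathcal{L}^{\otimes p})$ is injective for all $\mathcal{L}\notin\Theta$.

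\begin{lemma}\label{lem:Tame}
Let $\delta>0$. Every curve $X$ has connected covers $X'$ of depth $0$ and arbitrarily large genus with the following properties.
\begin{enumerate}
\item $X'$ has at most $\delta\kappa(X')$ nodes.
\item If a component of $X'$ has genus $\gamma\geq 2$ and $p$-rank $\sigma$, then $\gamma-\sigma\leq\delta(\gamma-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\neq p$ be a prime with $\ell\geq 3/\delta$, and set $X_1=X[\ell]$. The graph $\Sigma(X_1)$ has no separating edges. Indeed, both sides of a separating node of $X$ have positive arithmetic genus, so its preimages join the connected components above the two sides in a complete bipartite pattern, with at least $\ell$ on each side. A non-separating edge lies in the support of a cycle, and its preimages lie in the support of the pullback of this cycle.

Let $X_2\to X_1$ be the maximal abelian cover of exponent $\ell$, and let $d$ be its degree. The map $H^1(X_1,\mu_\ell)\to H_1(\Sigma(X_1),\Z/\ell\Z)$ that records the Kummer exponents on the edges is surjective, as it is dual to the inclusion of $H^1(\Sigma(X_1),\Z/\ell\Z)$ in $H^1(X_1,\Z/\ell\Z)$. There are thus $d/\ell$ annuli above each edge. Since the cover is split over discs, $X_2$ has at most $3\kappa(X_1)d/\ell\leq\delta\kappa(X_2)$ nodes.

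We now take $X'=X_2[\ell']$ for a large prime $\ell'$. This preserves (1). For (2), let $C$ be a component of $X_2$ of genus $\gamma\geq 2$, with Jacobian $J$. We claim that $\Theta$ contains $O(\ell'^{\,2\gamma-2})$ points of $J[\ell']$. Take a curve through $0$ that is a complete intersection of divisors in a fixed very ample class and has no component in $[\ell']\Theta$. Its inverse image under $[\ell']$ contains $J[\ell']$ and meets $\Theta$ properly, with intersection number $O(\ell'^{\,2\gamma-2})$. This proves the claim.

The orbits of $\mathcal{L}\mapsto\mathcal{L}^{\otimes p}$ on $J[\ell']$ have fewer than $\ell'$ elements, so all but $O(\ell'^{\,2\gamma-1})$ points lie in nonzero orbits that avoid $\Theta$. Frobenius is bijective on the corresponding part of
\[
H^1(C[\ell'],\OO_{C[\ell']})=\bigoplus_{\mathcal{L}\in J[\ell']}H^1(C,\mathcal{L}).
\]
The $p$-rank of $C[\ell']$ is therefore at least $(\gamma-1)\ell'^{\,2\gamma}(1-O(1/\ell'))$, and its genus is $(\gamma-1)\ell'^{\,2\gamma}+1$. This gives (2) for large $\ell'$.
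\end{proof}

\section{Covers with many long edges}\label{sec:Main}

In this section we prove Theorem \ref{thm:Main}. We first look for a class $c$ such that $\omega_c$ has many simple zeros, with a bound on the derivative that does not depend on the curve. We then study $X_n(c)$ near such a zero and replace the pieces of positive genus by annuli.

\subsection{Logarithmic forms on the special fiber}\label{sec:LogForms}

Let $C/k$ be a curve of genus $\gamma\geq2$ and $p$-rank $\sigma$, and let $V$ be the group of regular differential forms on $C$ of the shape $dF/F$. Recall from \cite{Ser58} that $V\simeq\Pic(C)[p]$ is an $\F_p$-vector space of dimension $\sigma$. It is fixed by the Cartier operator, and $V\otimes k$ injects into $H^0(C,\Omega^1_C)$.

\begin{lemma}\label{lem:LogForms}
Suppose that $\sigma\geq 1$ and let $S_0\subset C(k)$ be finite. There are $\omega,\omega'\in V$ with $\omega\neq0$, and a set $\mathcal{P}\subset C(k)\setminus S_0$ of zeros of $\omega$ at which $\omega'$ does not vanish, such that
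\begin{align*}
\sum_{P\in\mathcal{P}}\ord_P(\omega)&\geq(\gamma-1)-5(\gamma-\sigma)-2|S_0|,\\
\sum_{P\in\mathcal{P}}\ord_P\big(d(\omega/\omega')\big)&\leq 6(\gamma-1).
\end{align*}
\end{lemma}

\begin{proof}
If all forms in a nonzero subspace $V'\subset V$ vanish on an effective divisor $B$, then Clifford's theorem gives
\begin{equation}\label{eq:Clifford}
\deg B\leq 2(\gamma-\dim V').
\end{equation}
Let $S$ be the union of $S_0$ and the common zeros of $V$. By \eqref{eq:Clifford} we have $|S|\leq|S_0|+2(\gamma-\sigma)$.

For $P\in S$ and $\omega\in V$, let $V_P(\omega)\subset V$ be the subspace of forms of order at least $\ord_P(\omega)$ at $P$, and let $i_P(\omega)$ be its codimension. For fixed $P$ these subspaces form a chain, so the proportion of $\omega$ with $i_P(\omega)=i$ is at most $p^{-i}$. The average of $i_P$ over $V$ is thus at most $\sum_i ip^{-i}\leq 2$. Since $i_P$ is maximal at $0$, the same holds for the average over $V\setminus\{0\}$. We can therefore choose $\omega\neq0$ with $\sum_{P\in S}i_P(\omega)\leq2|S|$. Applying \eqref{eq:Clifford} to $V'=\bigcap_{P\in S}V_P(\omega)$, which contains $\omega$, we find
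\[
\sum_{P\in S}\ord_P(\omega)\leq 2(\gamma-\sigma)+4|S|\leq 10(\gamma-\sigma)+4|S_0|.
\]
At any point outside $S$, at least half of the elements of $V$ do not vanish. By averaging, there is an $\omega'$ that does not vanish at half or more of the zeros of $\omega$ outside $S$, counted with multiplicity. We let $\mathcal{P}$ be the set of these zeros. Since $\omega$ has $2\gamma-2$ zeros in total, this gives the first inequality.

For the second we can assume that $\mathcal{P}\neq\emptyset$, so that $\omega/\omega'$ is non-constant. If $\omega=u^p\omega'$, then the Cartier operator gives $\omega=u\omega'$, so that $u\in\F_p$. The function $\omega/\omega'$ is thus separable. Its degree is at most $2\gamma-2$, and we conclude by the Riemann--Hurwitz formula.
\end{proof}

\subsection{Uniformly simple zeros}\label{sec:Zeros}

The zeros in Lemma \ref{lem:LogForms} can have high multiplicity. We separate them in characteristic zero by moving in a $p$-adic pencil. By a \emph{residue disc} we mean the set of points that reduce to a given smooth point of the stable reduction. We give it a coordinate $x$ that lifts a local parameter.

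\begin{proposition}\label{pro:Zeros}
Suppose that $X$ has properties \textup{(1)} and \textup{(2)} of Lemma \ref{lem:Tame} for $\delta=1/20$. There are a class $c\in T(X)\setminus pT(X)$ and at least $\kappa(X)/4$ points $Q\in X(K)$, each lying in a residue disc, such that after translating the coordinate to $x(Q)=0$ we have
\begin{equation}\label{eq:Zero}
\omega_c=\sum_{j\geq2}b_jx^{j-1}dx,\qquad b_j\in\OO,\qquad v(b_2)\leq48.
\end{equation}
\end{proposition}

\begin{proof}
Write $\kappa=\kappa(X)$. We apply Lemma \ref{lem:LogForms} to every component of genus at least two, with $S_0$ the set of points above the nodes. Let $\mathcal{P}$ be the union of the resulting sets. For $P\in\mathcal{P}$, put $h_P=\ord_P(\omega)$ and $d_P=\ord_P(d(\omega/\omega'))$.

The number $\kappa$ is the sum of $\gamma-1$ over all components plus the number of nodes, and there are no more rational components than nodes. The sum of $\gamma-1$ over the components with $\gamma\geq2$ thus lies between $(1-\delta)\kappa$ and $\kappa$. We obtain
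\begin{equation}\label{eq:Totals}
\sum_{P\in\mathcal{P}}h_P\geq(1-5\delta)(1-\delta)\kappa-4\delta\kappa\geq\kappa/2,
\qquad
\sum_{P\in\mathcal{P}}d_P\leq6\kappa.
\end{equation}

We next lift the forms. Let $\mathcal{X}/\OO$ be the stable model. The forms $\omega$ correspond to $p$-torsion line bundles on the components, where we use the trivial bundle in genus at most one. These come from a $p$-torsion point of $\Pic^0(\mathcal{X}_k)$, as the $k$-points of a torus are uniquely $p$-divisible. The group scheme $\Pic^0_{\mathcal{X}/\OO}$ is semi-abelian \cite[Section 9.4]{BLR90}, so its $p$-torsion is flat and quasi-finite over $\OO$. The point therefore lifts to a line bundle $\mathcal{L}$ on $\mathcal{X}$ with a trivialization of $\mathcal{L}^{\otimes p}$.

Near $P\in\mathcal{P}$, the $p$-th power of a generator of $\mathcal{L}$ is a unit $F$, and $dF/F$ reduces to $\omega$. Let $c_0\in T(X)$ lift the class of the $\mu_p$-torsor attached to $\mathcal{L}$, which is locally $y^p=F$. On the residue disc $D_P$ of $P$, the unit $f_{c_0}/F$ is a $p$-th power. It follows that $\omega_{c_0}$ reduces to the expansion of $\omega$ at $P$. In particular $c_0\notin pT(X)$. In the same way we lift the forms $\omega'$ to a class $c'$.

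On $D_P$ the form $\omega_{c'}$ is a unit times $dx$, so that $\varphi_P=\omega_{c_0}/\omega_{c'}$ lies in $\OO[[x]]$. For $a\in p\Z_p$, the series $\varphi_P-a$ has Weierstrass degree $h_P$, and its derivative $\varphi_P'$ has Weierstrass degree $d_P$. By the Weierstrass preparation theorem,
\begin{equation}\label{eq:Resultant}
\sum_{\varphi_P(Q)=a}v(\varphi_P'(Q))=\sum_{\varphi_P'(Q')=0}v(\varphi_P(Q')-a),
\end{equation}
since both sides are equal to $\sum_{Q,Q'}v(x(Q)-x(Q'))$. Here zeros are counted with multiplicity.

Give $p\Z_p$ its Haar probability measure. For $b\in\OO$ and real $s\geq1$, the set of $a$ with $v(b-a)>s$ has measure at most $p^{-\lfloor s\rfloor}$. The average of $v(b-a)$ is thus at most $1+\sum_{j\geq1}p^{-j}\leq2$. By \eqref{eq:Totals} and \eqref{eq:Resultant}, there is an $a\in p\Z_p$ with
\[
\sum_{P\in\mathcal{P}}\ \sum_{\varphi_P(Q)=a}v(\varphi_P'(Q))\leq12\kappa.
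\]
The zeros $Q$ in this sum are then simple, and there are at least $\kappa/2$ of them. At most $\kappa/4$ have $v(\varphi_P'(Q))>48$. We take $c=c_0-ac'$, so that $\omega_c=(\varphi_P-a)\omega_{c'}$ on $D_P$. The remaining zeros satisfy \eqref{eq:Zero}.
\end{proof}

\begin{lemma}\label{lem:Standard}
Let $Q$ satisfy \eqref{eq:Zero} and set $D_Q=\{v(x)>52\}$. There is a coordinate $u$ on $D_Q$ with $v(u)=v(x)+\frac12v(b_2/2)$ such that $f_c$ is a constant multiple of $\exp(u^2)$. We have $D_Q=\{v(u)>r_Q\}$ with $r_Q\leq76$, and the discs $D_Q$ for distinct $Q$ are disjoint.
\end{lemma}

\begin{proof}
The primitive of $\omega_c$ that vanishes at $Q$ is
\[
\frac{b_2}{2}x^2\Big(1+\sum_{j\geq3}\frac{2b_j}{jb_2}x^{j-2}\Big).
\]
On $D_Q$, the $j$-th term in the sum has valuation greater than $52(j-2)-(j-1)-48\geq2$. The last factor thus has a square root of absolute value $1$, also for $p=2$. We let $u$ be a square root of the primitive. Then $\exp(u^2)$ converges on $D_Q$ and has the same logarithmic derivative as $f_c$. Two of the discs $D_Q$ are either equal or disjoint, and $\omega_c=2u\,du$ has only one zero on $D_Q$.
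\end{proof}

\subsection{The local replacement}\label{sec:Local}

For odd $p$ we fix $\lambda$ with $\lambda^{p-1}=-p$. For $p=2$ we fix $\theta$ with $\theta^2=2\theta+2$, so that $v(\theta)=1/2$, and a primitive cube root of unity $\varrho$. We define integers $q,e$ and functions $E,F$ by Table \ref{tab:Data}. Note that $p\nmid e$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $q$ & $e$ & $E(\xi)$ & $F(w)$\\
\hline
$p\neq2$ & $p$ & $p-2$ & $\exp(\lambda^p\xi^2)$ & $w^p-\frac12w^{2-p}$\\
\hline
$p=2$ & $4$ & $1$ & $\exp(4\xi^2+4\theta\xi)$ & $w^4+w^2+\varrho+w^{-1}$\\
\hline
\end{tabular}
\medskip
\caption{The cover $y^q=E(\xi)$ will be replaced by $\xi=F(w)$.}\label{tab:Data}
\end{table}

For $R\in|K^*|$ slightly larger than $1$, we set $\Delta=\{|\xi|<R\}$ and $\Delta^*=\{1<|\xi|<R\}$. Let $W\to\Delta$ be the $\mu_q$-torsor $y^q=E(\xi)$. We first give integral equations for $W$. In these, $h$ denotes a series in $\OO[[\xi]]$ that converges on a disc of radius greater than $1$.

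Let $p$ be odd. We have $E=1+\lambda^p(\xi^2+ph)$. With $y=1+\lambda z$, the equation of $W$ becomes
\begin{equation}\label{eq:Odd}
z^p-z+\sum_{i=2}^{p-1}\binom{p}{i}\lambda^{i-p}z^i=\xi^2+ph.
\end{equation}
The coefficients in the sum are divisible by $\lambda$, so this reduces to $z^p-z=\xi^2$.

Let $p=2$. We have $E=1+4(\xi^2+\theta\xi)+8h$, where $h$ reduces to $\xi^4$. We put
\[
y^2=1+2s,\qquad\tau=s+\xi,\qquad y=1+\theta\tau+2z.
\]
Then $W$ is given by the two equations
\begin{align}
s^2+s&=\xi^2+\theta\xi+2h,\label{eq:TwoA}\\
z^2+(1+\theta\tau)z&=G,\label{eq:TwoB}
\end{align}
where $G=\frac12(s-\theta\tau-(1+\theta)\tau^2)$. Substituting $\xi=\tau-s$ in $\xi^2+\theta\xi$ and using $\theta^2=2\theta+2$, we deduce from \eqref{eq:TwoA} that
\begin{align}
(1+\theta+2\tau)s&=\tau^2+\theta\tau+2h,\label{eq:TwoC}\\
(1+\theta+2\tau)G&=h-(1+\theta)\tau-(1+3\theta)\tau^2-(1+\theta)\tau^3.\label{eq:TwoD}
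\end{align}
The equations thus reduce to
\begin{equation}\label{eq:TwoRed}
s=\tau^2,\qquad\tau^2+\tau=\xi,\qquad z^2+z=\tau^3+\xi^4+\xi.
\end{equation}

To compare $W$ with the map $F$, we use a form of Hensel's lemma. Let $\RR$ be the ring of Laurent series in $w$ with coefficients in $\OO$ that converge on some annulus $1<|w|<R'$. Reducing the coefficients gives a homomorphism $\RR\to k((w^{-1}))$.

\begin{lemma}\label{lem:Hensel}
Let $H\in\RR$, $P\in\RR[Z]$ and $\varpi\in\mathfrak{m}$. Every solution of $Z^p-Z=\overline{H}$ in $k((w^{-1}))$ lifts to a solution of $Z^p-Z=H+\varpi P(Z)$ in $\RR$.
\end{lemma}

\begin{proof}
We translate $Z$ by an element of $\OO[w]$ that lifts the polynomial part of the solution. The cross terms are divisible by $p$, so the equation keeps its shape. We can thus assume that the solution and $\overline{H}$ lie in $w^{-1}k[[w^{-1}]]$. For $R'$ close to $1$, the function $H$ and the coefficients of $\varpi P$ then have absolute value less than $1$ on $1<|w|<R'$.

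Over each closed subannulus, $Z\mapsto Z^p-H-\varpi P(Z)$ is a contraction of a ball of functions of radius less than $1$. The iterates of $0$ converge to a solution $z$ with $|z|<1$ on $1<|w|<R'$. This implies that $z\in\RR$ and $\overline{z}\in w^{-1}k[[w^{-1}]]$. The reduced equation has only one solution in this ideal.
\end{proof}

\begin{proposition}\label{pro:Local}
Let $W'=\{R^{-1/e}<|w|<R^{1/q}\}$. For $R$ close to $1$ the following hold.
\begin{enumerate}
\item $W$ is connected over $\Delta^*$.
\item $F:W'\to\Delta$ is a cover of degree $q+e$. It is split over every residue class of $\{|\xi|\leq1\}$.
\item Over $\Delta^*$, the part $|w|>1$ of $W'$ is isomorphic to $W|_{\Delta^*}$, and the part $|w|<1$ is isomorphic to the Kummer cover $\eta^e=\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails, then $E$ is a $p$-th power on $\Delta^*$. For odd $p$, equation \eqref{eq:Odd} then gives a function $z$ on $\Delta^*$ with $|z|^p=|\xi|^2$. For $p=2$, equation \eqref{eq:TwoA} gives a function $s$ with $|s|=|\xi|$, and \eqref{eq:TwoC} gives $|\tau|^2=|\xi|$. Both are impossible, since the absolute value of a unit on $\Delta^*$ is a constant times an integral power of $|\xi|$.

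The map $F:\mathbb{G}_m\to\mathbb{A}^1$ is finite of degree $q+e$ over $\OO$. We have $|F|=|w|^q$ for $|w|>1$ and $|F|=|w|^{-e}$ for $|w|<1$, so that $W'=F^{-1}(\Delta)$. Modulo $p$, the derivative $F'$ is a unit times $w^{-e-1}$. It follows that $F'$ has no zeros on $W'$ and that the reduction of $F$ is finite \'etale. This proves (2).

On $|w|<1$, the function $w^eF$ is a unit in $\OO[[w]]$, so it has an $e$-th root. This gives the second half of (3). For the first half, both covers of $\Delta^*$ are connected of degree $q$, so that any morphism between them is an isomorphism. It thus suffices to show that $E(F(w))$ has a $q$-th root in $\RR$.

Let $p$ be odd. For $\xi=F(w)$ we have
\[
\xi^2=(w^2)^p-w^2+\tfrac14w^{4-2p}.
\]
The map $Z\mapsto Z^p-Z$ is surjective on $k[[w^{-1}]]$, so $z^p-z=\xi^2$ has a solution in $k((w^{-1}))$. By Lemma \ref{lem:Hensel}, this lifts to a solution of \eqref{eq:Odd}.

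Let $p=2$. Choose $\beta\in k$ with $\beta^2+\beta=\overline{\varrho}$, so that $\beta^4+\beta=1$. The series
\[
\overline{\tau}=w^2+\beta+w^{-1}+w^{-2}+w^{-4}+w^{-8}+\cdots
\]
satisfies $\overline{\tau}^2+\overline{\tau}=\overline{F}$. By Lemma \ref{lem:Hensel}, $\overline{\tau}^2$ lifts to a solution $s\in\RR$ of \eqref{eq:TwoA} with $\xi=F(w)$, and $\tau=s+\xi$ reduces to $\overline{\tau}$. Since $1+\theta+2\tau$ is a unit in $\RR$, equation \eqref{eq:TwoD} shows that $G\in\RR$ and $\overline{G}=\overline{\tau}^3+\xi^4+\xi$. Modulo $k[[w^{-1}]]$ we have
\[
\overline{\tau}^3\equiv w^6+\beta w^4+w^3+(1+\beta^2)w^2.
\]
As $(1+\beta^2)^2=\beta$, this gives $\overline{G}\equiv\zeta^2+\zeta$ for $\zeta=w^3+(1+\beta^2)w^2+\xi^2+\xi$. The reduction of \eqref{eq:TwoB} thus has a solution, and we conclude by a second application of Lemma \ref{lem:Hensel}.
\end{proof}

\subsection{Surgery}\label{sec:Surgery}

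We now apply the local replacement at the zeros from Proposition \ref{pro:Zeros}.

\begin{proposition}\label{pro:Surgery}
Let $L\geq1$ be an integer. Every curve $X$ has a connected cover $Y$ of depth at most $2pL+155$ that carries a cut system of length $L$ and size $m$, where
\[
\frac{\kappa(Y)}{15p}\leq m<\kappa(Y).
\]
\end{proposition}

\begin{proof}
After passing to a cover of depth $0$, we can assume by Lemma \ref{lem:Tame} that Proposition \ref{pro:Zeros} applies and that $\kappa=\kappa(X)\geq60$. Let $M$ be the largest even integer with $M\leq\kappa/4$, and let $\mathcal{Q}$ be a set of $M$ of the points given there. We set $n=2eL+154$ and $\nu=p^n/q$.

\emph{The discs.} For $Q\in\mathcal{Q}$, let $u$ be the coordinate on $D_Q$ from Lemma \ref{lem:Standard}. We define a new coordinate $\xi$ by
\begin{equation}\label{eq:Xi}
u=(p^{n-1}\lambda^p)^{1/2}\xi\quad(p\neq2),\qquad u=2^{n/2}(\xi+\theta/2)\quad(p=2).
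\end{equation}
Let $B_Q=\{|\xi|\leq1\}$, and let $\Delta_Q\subset D_Q$ be the corresponding copy of $\Delta$. On $\Delta_Q$, the function $\exp(u^2)$ is a constant multiple of $E(\xi)^\nu$. The cover $X_n(c)$ thus consists of $\nu$ copies of $W$ over $\Delta_Q$.

The radius of $B_Q$ in the coordinate $u$ has valuation between $n/2$ and $(n+1)/2$. It follows that $D_Q\setminus B_Q$ is an annulus of length at least $n/2-76\geq eL$, and that the radius of $B_Q$ in the coordinate $x$ is at least $|p|^{n+1}$.

\emph{The auxiliary cover.} Since $M$ is even, we can choose signs such that $\sum_{Q\in\mathcal{Q}}\pm Q$ has degree zero. The class of this divisor is divisible by $e$. Extracting an $e$-th root of a suitable function, we obtain a connected cyclic branched cover $A\to X$ of degree $e$ that is totally ramified over $\mathcal{Q}$ and \'etale elsewhere. For $p=2,3$ this is $A=X$. Over $D_Q$, the cover $A$ is the disc $\eta^e=\xi$. The inverse image $A_Q$ of $D_Q\setminus B_Q$ in $A$ is thus an annulus of length at least $L$.

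\emph{The cover $Y$.} Let $U=X\setminus\bigcup_{Q\in\mathcal{Q}}B_Q$. Over $U$ we take the disjoint union of $X_n(c)|_U$ and $\nu$ copies of $A|_U$. Over each $\Delta_Q$ we take $\nu$ copies of $W'$. By Proposition \ref{pro:Local}, these covers are isomorphic over $U\cap\Delta_Q=\Delta_Q^*$. They glue to a cover $Y\to X$ of degree $\nu(q+e)$.

\emph{The cut system.} Fix $Q_0\in\mathcal{Q}$, and consider the $m=\nu(M-1)$ copies in $Y$ of the annuli $A_Q$ with $Q\neq Q_0$. Their complement is the union of the following sets.
\begin{itemize}
\item The space $X_n(c)|_U$. It is connected, since $X_n(c)$ is connected and each copy of $W$ meets it in a connected set.
\item The copies of $W'$ over $\Delta_{Q_0}$, and the parts $|w|\geq1$ of the other copies of $W'$. Each of these is connected and meets $X_n(c)|_U$.
\item The $\nu$ copies of $A$, with the discs over $B_{Q_0}$ and over the $D_Q$ for $Q\neq Q_0$ removed. Each of these is connected and meets a copy of $W'$ over $\Delta_{Q_0}$.
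\end{itemize}
The complement is therefore connected, and so is $Y$. Shrinking the annuli to length $L$ gives a cut system, with
\[
\frac{m}{\kappa(Y)}=\frac{M-1}{(q+e)\kappa}.
\]
Since $\kappa/5\leq M-1<\kappa$ and $q+e\leq3p$, we obtain the bounds on $m$.

\emph{The depth.} Let $D\simeq\{v(x')>0\}$ be an open disc in $X$, and let $D'=\{v(x')>n+1\}$. If $D'\subset U$, then $X_n(c)$ and $A$ are split over $D'$, and thus so is $Y$. Otherwise $D'$ meets some $B_Q$. Then $D$ lies in the residue disc of $Q$, and $D'$ lies in an open disc of radius $|p|^{n+1}$ for the coordinate $x$. This open disc is contained in a residue class of $B_Q$, over which $Y$ is split by Proposition \ref{pro:Local}. The depth is thus at most $n+1\leq2pL+155$.
\end{proof}

\begin{remark}
For odd $p$ we can follow the genus through the construction. Each copy of $W$ that we remove carries genus $(p-1)/2$. Of this, $(p-3)/2$ reappears through a ramification point on a copy of $A$, and the remaining $1$ is the new edge.
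\end{remark}

\subsection{The main theorem}\label{sec:Induction}

\begin{theorem}\label{thm:Main}
Let $\varepsilon>0$ and let $L\geq1$ be an integer. Every curve $X/K$ of genus at least two has a connected finite \'etale cover $Y$ such that $\Sigma(Y)$ contains at least $(1-\varepsilon)g(Y)$ edges of length at least $L$ whose removal leaves it connected. In particular, $t(Y)\geq(1-\varepsilon)g(Y)$.
\end{theorem}

\begin{proof}
For $0<\delta\leq1$ we consider the following statement.
\begin{quote}
$(\ast_\delta)$\quad For every integer $L\geq1$ there is an $N$ such that every curve has a connected cover $Y$ of depth at most $N$ with $t_L(Y)\geq(1-\delta)\kappa(Y)$.
\end{quote}
This is trivial for $\delta=1$. We show that $(\ast_\delta)$ implies $(\ast_{\delta'})$ for $\delta'=(1-\frac{1}{30p})\delta$.

Fix $L$ and an integer $r\geq4/\delta$, and let $N$ be given by $(\ast_\delta)$ for the length $rL$. Let $X$ be a curve. By Proposition \ref{pro:Surgery}, it has a connected cover $Y$ of depth at most $N'=2p(L+2N)+155$ with a cut system of length $L+2N$ and size $m$, where $\kappa(Y)/(15p)\leq m<\kappa(Y)$.

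We apply $(\ast_\delta)$ to the cut curve $Y^\dagger$. This gives a connected cover $Z\to Y^\dagger$ of some degree $d$ and of depth at most $N$, with
\[
t_{rL}(Z)\geq(1-\delta)\,d\,(\kappa(Y)-m).
\]
Let $Y'\to Y$ be a pasting of $Z$. By Lemma \ref{lem:Paste},
\begin{align*}
t_L(Y')&\geq(1-\delta)\,d\,(\kappa(Y)-m)+(1-\delta/2)\,dm\\
&=(1-\delta)\kappa(Y')+\delta dm/2\ \geq\ (1-\delta')\kappa(Y').
\end{align*}
The cover $Y'\to X$ has depth at most $N+N'$, which does not depend on $X$. This proves $(\ast_{\delta'})$.

By induction, $(\ast_\delta)$ holds for all $\delta>0$. To finish, we replace $X$ by a cover of genus at least $2/\varepsilon$, apply $(\ast_{\varepsilon/2})$ and use Remark \ref{rem:Edges}.
\end{proof}

\section{Applications and Galois covers}\label{sec:Applications}

We first translate Theorem \ref{thm:Main} into statements about Jacobians and towers. We then return to the unmodified covers $X_n(c)$ to obtain a result for Galois covers.

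\subsection{Monodromy and component groups}

\begin{corollary}\label{cor:Component}
Let $X$ be a curve of genus at least two over $\overline{\Q}_p$, let $\varepsilon>0$ and let $L\geq1$ be an integer. There is a connected cover $Y\to X$, of genus $g$ say, with the following properties.
\begin{enumerate}
\item For $\ell\neq p$, the monodromy operator on $H^1(Y,\Q_\ell)$ has rank at least $(1-\varepsilon)g$.
\item The tempered fundamental group of $Y_{\C_p}$ has a discrete free quotient of rank at least $(1-\varepsilon)g$.
\item If $Y$ has a semistable model over a finite extension of $\Q_p$ with ramification index $e_0$, then the geometric component group of its Jacobian over this field has order at least $(e_0L)^{(1-\varepsilon)g}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The cover from Theorem \ref{thm:Main} for $K=\C_p$ descends to $\overline{\Q}_p$. The rank in (1) is $t(Y)$, and the quotient in (2) is $\pi_1(\Sigma(Y))$. The order in (3) is the sum, over the spanning trees of $\Sigma(Y)$, of the product of the thicknesses of the edges outside the tree, see \cite[Section 9.6]{BLR90}. The thickness of an edge is a positive integer, equal to $e_0$ times its length. It now suffices to consider one spanning tree that avoids the edges given by Theorem \ref{thm:Main}.
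\end{proof}

\subsection{Limits in towers}

We call a tower of connected covers of $X$ \emph{cofinal} if every connected cover of $X$ is dominated by one of its members.

\begin{corollary}\label{cor:Limits}
For every curve $X$ and every $\alpha\in[0,1]$, there is a cofinal tower $(Y_i)$ of covers of $X$ with $t(Y_i)/g(Y_i)\to\alpha$.
\end{corollary}

\begin{proof}
There are countably many covers of $X$. It thus suffices to show that for every curve, each point of $[0,1]$ is a limit of values of $\gab/\kappa$ on its connected covers.

Let $0<\varepsilon<1/4$. By Theorem \ref{thm:Main} there is a cover $Y$ with $\kappa(Y)\geq1/\varepsilon$ and $\gab(Y)\leq\varepsilon\kappa(Y)$ that has a cut system of length $1$ and size $1$. We form $Y^\dagger$ with $L=1$ and $N=0$. By Lemma \ref{lem:Tame}, it has a connected cover $Z$ of depth $0$ and some degree $d$ with $t(Z)\leq\varepsilon\kappa(Z)$. This gives $\gab(Z)\geq(1-2\varepsilon)d\kappa(Y)$.

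Consider the disjoint union of $i$ copies of $Z$ and $j$ copies of $Y^\dagger$. We number the sheets over the two caps by $\Z/(id+j)\Z$, in such a way that each connected component receives the same numbers over both caps. Matching sheet $a$ with sheet $a+1$ gives a connected pasting $Y'\to Y$. We have
\[
\frac{\gab(Y')}{\kappa(Y')}=\frac{i\,\gab(Z)+j\,\gab(Y)}{(id+j)\,\kappa(Y)}.
\]
As $i$ and $j$ vary, the closure of these values contains $[\varepsilon,1-2\varepsilon]$.
\end{proof}

\subsection{Galois covers}

For a fixed curve we can make all zeros of $\omega_c$ simple, at the cost of uniformity. The map $c\mapsto\omega_c$ is the Hodge--Tate map, see the introduction of \cite{Lep13}. We give a direct proof of what we need over our field $K$.

\begin{lemma}\label{lem:Generic}
For $c\in T(X)$, the forms $\omega_c$ on the open discs of $X$ are the restrictions of a single regular form on $X$. There is a $c\notin pT(X)$ for which this form has $2\kappa(X)$ simple zeros.
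\end{lemma}

\begin{proof}
We embed $X$ in its Jacobian $J$, so that $T(X)=H^1(J,\Z_p(1))$. Lemma \ref{lem:Kummer} attaches a form to $c$ on every open polydisc in $J$, compatibly with pullbacks. Since $c$ is invariant under translations, these are the restrictions of one invariant form on $J$. This gives the first statement.

We claim that these invariant forms span the cotangent space of $J$. If not, they all kill a nonzero tangent vector $\partial$. By Lemma \ref{lem:Kummer}, every $c$ then pulls back to zero under the map $x\mapsto\exp_J(x\partial)$ from a small open disc. This map thus lifts through $[p^n]:J\to J$ for all $n$. The lift that sends $0$ to $0$ is $x\mapsto\exp_J(x\partial/p^n)$ near the origin. Rescaling, we find that $x\mapsto\exp_J(x\partial)$ extends to an analytic map $\mathbb{A}^1\to J$. Every such map is constant by \cite{Che94}, which is a contradiction.

The forms $\omega_c$ thus form a subgroup that spans $H^0(X,\Omega^1_X)$. Such a subgroup is Zariski dense, since $K$ has characteristic zero. By Bertini's theorem it contains a form with simple zeros. We conclude by dividing $c$ by a power of $p$.
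\end{proof}

\begin{theorem}\label{thm:Galois}
Let $\alpha_p=\min\{1,2/(p-1)\}$ and let $\varepsilon>0$. Every curve $X/K$ of genus at least two has a connected Galois cover $Y$ with metabelian Galois group such that $t(Y)\geq(\alpha_p-\varepsilon)g(Y)$.
\end{theorem}

\begin{proof}
Let $c$ be as in Lemma \ref{lem:Generic}. As in Lemma \ref{lem:Standard}, every zero $Q$ of $\omega_c$ has a neighborhood on which $f_c$ is a constant multiple of $\exp(u^2)$. For all $j$ at least some $j_0$, formula \eqref{eq:Xi} with $j$ in place of $n$ defines a closed disc $\{|\xi|\leq1\}$ in this neighborhood. The boundary points $\zeta_{Q,j}$ of these discs are pairwise distinct.

The cover $X_j(c)$ consists of $p^j/q$ copies of $W$ near this disc. Each copy has a point of positive genus above $\zeta_{Q,j}$. Indeed, its residue field contains the function field of $z^p-z=\xi^2$ for odd $p$, and by \eqref{eq:TwoRed} that of the elliptic curve $z^2+z=\tau^3$ for $p=2$. For $n\geq j$, the points of $X_n(c)$ above these points again have positive genus. The number $s_n$ of components of positive genus of $X_n=X_n(c)$ thus satisfies
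\[
s_n\geq2\kappa(X)\sum_{j=j_0}^np^j/q=\alpha_p\,\kappa(X_n)-O(1).
\]

Let $Y=X_n[\ell]$, and let $d$ be its degree over $X_n$. This cover is canonically attached to $X_n$, so it is Galois over $X$, with metabelian group. A component of genus $\gamma\geq1$ contributes $d(\gamma-1+\ell^{-2\gamma})$ to $\gab(Y)$, and a rational component contributes nothing. We find $\gab(Y)\leq d\,(g(X_n)-(1-\ell^{-2})s_n)$, so that
\[
\frac{t(Y)}{\kappa(Y)}\geq\frac{(1-\ell^{-2})s_n-1}{\kappa(X_n)}.
\]
We conclude by taking $n$ and $\ell$ large.
\end{proof}

\subsection{Future directions}

We end with three questions that our method leaves open.

The first concerns Galois covers for $p\geq5$. Theorem \ref{thm:Galois} gives the lower bound $2/(p-1)$, and taking the Galois closure of a cover from Theorem \ref{thm:Main} need not preserve the ratio $t/g$. We do not know the supremum of $t/g$ over the Galois covers of a curve with good reduction, or whether it is less than $1$.

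The second concerns the rate of convergence. In the proof of Theorem \ref{thm:Main} the depth grows at least exponentially with the number of steps, so the degrees become very large. It would be interesting to know whether every curve has infinitely many covers with $\gab(Y)\leq g(Y)^{1-\delta}$ for some $\delta>0$, or even with $\gab(Y)$ bounded.

The third concerns curves over number fields. Our covers are then defined over $\overline{\Q}$, but they are constructed at a single place. One can ask whether there are covers that are almost totally degenerate at finitely many prescribed places at once.

\end{document}
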